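# A positive spectral shift function in the complex plane and the sharp constant in Matsaev's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We associate an explicit nonnegative function $\kappa$ on the complex plane with every compact non-self-adjoint perturbation of a self-adjoint operator. It enters a trace formula for smooth test functions in which the complex eigenvalues appear separately. Nothing is assumed about these eigenvalues or about the growth of the resolvent. We give two applications. First, every perturbation in the Schatten class of order $n\ge2$ has an integrable spectral shift function of order $n$ on the real line. This removes self-adjointness of the perturbation from the theorem of Koplienko and Potapov–Skripka–Sukochev, and we determine all the data that can occur. Second, the best constant in Matsaev's inequality between the real and imaginary parts of a Volterra operator is $\max(\tan\frac{\pi}{2p},\cot\frac{\pi}{2p})$ for every $1<p<\infty$. Gohberg and Kreĭn obtained this value when $p$ is a power of two.

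## 1. Introduction

For self-adjoint operators with trace class difference, the spectral shift function (SSF) of Lifshits and Kreĭn [Li, Kr] represents $\operatorname{Tr}(f(H)-f(H_0))$ as the integral of $f'$ against an integrable function. For Hilbert–Schmidt perturbations, Koplienko [Ko] obtained a formula of second order. He conjectured that the Schatten class of order $n$ admits a formula of order $n$, and this was proved by Potapov, Skripka and Sukochev [PSS].

The non-self-adjoint theory deals mostly with contractions and dissipative operators, whose spectrum stays on one side of the circle or the line (see [MN, MNP], and [PSS2] for higher orders). Bruneau, Frantz and Nicoleau [BFN] allow eigenvalues on both sides. They construct an SSF for relatively trace class perturbations under two hypotheses: there are locally finitely many non-real eigenvalues, and the resolvent grows at most polynomially near the real axis. Pavlov's examples [Pa] violate the first hypothesis, and the operator of integration on $L^2(0,1)$ violates the second. The examples in [BFN] also raise the question of how an SSF records the complex eigenvalues.

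Our aim is to answer this question for arbitrary compact perturbations. We take test functions $F$ on the plane, define $F(H)$ by the Weyl calculus of the pair $(\operatorname{Re}H,\operatorname{Im}H)$, and prove that
$$\operatorname{Tr}F(H)=\sum_jF(\lambda_j)+\frac1{2\pi}\int_{\mathbb C}\kappa\,\Delta F\,dx\,dy,\qquad \kappa\ge0. \tag{1.1}$$
Here the $\lambda_j$ are the eigenvalues of $H$. For purely imaginary perturbations, the SSFs of all orders $n\geq2$ on the real line are obtained from moments of $\kappa$. The general case reduces to this one.

The sign of $\kappa$ also gives sharp inequalities. Matsaev [Ma] proved that a Volterra operator, that is, a compact operator $Q$ with spectrum $\{0\}$, satisfies $\|\operatorname{Re}Q\|_p\le C_p\|\operatorname{Im}Q\|_p$ for $1<p<\infty$. This inequality underlies the known bounds on the variation of eigenvalues under non-self-adjoint Schatten class perturbations [Ha]. Gohberg and Kreĭn [GK, Chapter III] found the best constant $\cot\frac\pi{2p}$ for $p=2^k$; see also [NR]. The corresponding problem for scalar conjugate functions was solved for all $p$ by Pichorides [Pi] and Cole. To our knowledge, the operator problem has remained open whenever neither $p$ nor its conjugate exponent is an even integer. We solve it for all $p$.

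We are not aware of an earlier statement of (1.1), even for matrices. Its closest relative is the tracial joint spectral measure of Heinävaara [He]. That measure is obtained by inverting a Radon transform, and its density is a sum over the non-real roots of a Hermitian pencil. Our function $\kappa$ is a different sum over such roots, and it compares the pencil with the eigenvalues of $H$. Heinävaara's theorem is an essential ingredient in Section 6, together with Pichorides' subharmonic function. Section 5 uses the self-adjoint theorem of [PSS].

Notation. Hilbert spaces are complex and separable. The Schatten class of order $p$ is $\mathcal L_p$, with norm $\|\cdot\|_p$. We write points of the plane as $z=x+iy$ or $w=x+iy$. The spaces of test functions and Schwartz functions are $D$ and $\mathscr S$. Fourier transforms are normalized by $f(x)=\int\hat f(a)e^{iax}da$, and likewise in two variables. Eigenvalues are repeated according to algebraic multiplicity.

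## 2. Assumptions and main results

### 2.1. Abstract setting

Let $H_0$ be self-adjoint, possibly unbounded, and let $V$ be bounded. We write
$$H=H_0+V=A+iB,\qquad A=H_0+\operatorname{Re}V,\qquad B=\operatorname{Im}V.$$
For $F\in\mathscr S(\mathbb R^2)$, the Weyl calculus [An] is defined by
$$F(H):=\int_{\mathbb R^2}\hat F(a,b)\,e^{i(aA+bB)}\,da\,db. \tag{2.1}$$
The exponentials are unitary, so no resolvent estimate is needed. This calculus is linear but in general not multiplicative.

### 2.2. Assumptions

**Hypothesis 1.** The operator $B$ is compact.

**Hypothesis 2.** The operator $V$ belongs to $\mathcal L_n$ for an integer $n\ge2$.

Under Hypothesis 1, the non-real spectrum of $H$ consists of isolated eigenvalues $\lambda_j$ of finite multiplicity. They may accumulate on the real axis. For non-real $w=x+iy$ outside the spectrum, put
$$U(w):=I-2i(H-w)^{-1}(B-y).$$
This operator extends $(H-w)^{-1}(H-w)^*$ and is a compact perturbation of the unitary operator $(A-\bar w)(A-w)^{-1}$. Its spectrum outside the closed unit disk is therefore discrete.

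**Definition 2.1.** The *planar spectral shift function* of $H$ is
$$\kappa(w):=\sum_{|\mu|>1}\log|\mu|\ \ge 0,$$
where $\mu$ runs over the eigenvalues of $U(w)$. We call $F\in\mathscr S(\mathbb R^2)$ *admissible* in either of the following cases:

- (a) $F$ vanishes on a strip $|y|\le\varepsilon$, with $\varepsilon>0$;
- (b) $B\in\mathcal L_n$ for an integer $n\ge2$, and $\partial_y^kF(x,0)=0$ for $0\le k<n$.

### 2.3. Main results

Our first result is proved in Section 4.

**Theorem 2.2 (Trace formula in the plane).** *Assume Hypothesis 1. The sum defining $\kappa(w)$ is finite, and $\kappa=0$ for $|y|>\|B\|$. For every admissible $F$, the operator $F(H)$ is of trace class and*
$$\operatorname{Tr}F(H)=\sum_jF(\lambda_j)+\frac1{2\pi}\int_{\mathbb C}\kappa\,\Delta F\,dx\,dy, \tag{2.2}$$
*with absolute convergence. Moreover, for almost every $y>0$,*
$$\frac1{2\pi}\int_{\mathbb R}\kappa(x\pm iy)\,dx=\operatorname{Tr}(\pm B-y)_+-\sum_j(\pm\operatorname{Im}\lambda_j-y)_+ . \tag{2.3}$$

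Differentiating (2.3) in $y$ gives a formula of Levinson type for the number of eigenvalues beyond any horizontal line.

We now return to the real axis. Let $f(z)=\int e^{iaz}dm(a)$, where the complex measure $m$ satisfies $\int(1+|a|)^ne^{|a|\|V\|}d|m|<\infty$. This class contains $(z-w)^{-1}$ for $|\operatorname{Im}w|>\|V\|$. We set $f(H)=\int e^{iaH}dm(a)$ and
$$\mathcal R_n(f;H_0,V):=f(H_0+V)-\sum_{k<n}\frac1{k!}\frac{d^k}{dt^k}f(H_0+tV)\Big|_{t=0},\qquad \tilde f(z):=\sum_{k<n}f^{(k)}(x)\frac{(iy)^k}{k!}.$$

**Theorem 2.3 (SSF of order $n$ on the real line).** *Assume Hypothesis 2. Then $\sum_j|\operatorname{Im}\lambda_j|^n\le\|B\|_n^n$, and there is a unique $\eta_n\in L^1(\mathbb R;\mathbb C)$ such that, for all such $f$,*
$$\operatorname{Tr}\mathcal R_n(f;H_0,V)=\int_{\mathbb R}f^{(n)}(x)\,\eta_n(x)\,dx+\sum_j\big(f(\lambda_j)-\tilde f(\lambda_j)\big). \tag{2.4}$$
*It satisfies $\|\eta_n\|_{L^1}\le C_n\|V\|_n^n$. If $\operatorname{Re}V=0$, then*
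$$\eta_n=\frac1{2\pi}\big(m_{n-1}'-m_{n-2}\big),\qquad m_k(x):=\int_{\mathbb R}\frac{(iy)^k}{k!}\,\kappa(x+iy)\,dy. \tag{2.5}$$
*Conversely, let $\eta\in L^1(\mathbb R;\mathbb C)$, and let $(\lambda_j)$ be a non-real sequence with $\sum|\operatorname{Im}\lambda_j|^n<\infty$. Then $\eta$ and $(\lambda_j)$ are the SSF and the non-real eigenvalues of some pair satisfying Hypothesis 2.*

This is proved in Section 5. For the last result, proved in Section 6, put
$$\gamma_p:=\max\Big(\tan\frac\pi{2p},\ \cot\frac\pi{2p}\Big).$$

**Theorem 2.4 (Sharp form of Matsaev's theorem).** *Let $1<p<\infty$. The following inequalities hold, and $\gamma_p$ is optimal in each of them.*

1. *If $Q$ is a Volterra operator with $\operatorname{Im}Q\in\mathcal L_p$, then $\|\operatorname{Re}Q\|_p\le\gamma_p\|\operatorname{Im}Q\|_p$.*
2. *If $E_1,\dots,E_N$ are orthogonal projections with sum $I$, and $\mathcal TX:=i\sum_{j,k}\operatorname{sgn}(k-j)E_jXE_k$, then $\|\mathcal TX\|_p\le\gamma_p\|X\|_p$ for all $X\in\mathcal L_p$.*
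3. *The Hilbert transform on $L^p(\mathbb T;\mathcal L_p)$ has norm at most $\gamma_p$.*
4. *In finite dimension, let $h_j$ and $\lambda_j$ be all the eigenvalues of $H_0$ and $H$, ordered by increasing real part. Then*
$$\Big(\sum_j|\operatorname{Re}\lambda_j-h_j|^p\Big)^{1/p}\le\|\operatorname{Re}V\|_p+\gamma_p\|\operatorname{Im}V\|_p.$$

Section 7 applies Theorems 2.2 and 2.3 to Schrödinger operators, and Section 8 contains two examples.

## 3. Functional calculus

**Lemma 3.1.** *Let $B$ be bounded and self-adjoint.*

1. *If $F$ vanishes in a neighborhood of the strip $|y|\le\|B\|$, then $F(H)=0$.*
2. *Let $\hat f\in D(\mathbb R)$, and let $\chi\in D(\mathbb R)$ equal $1$ near $[-\|B\|,\|B\|]$. For $F(z)=\chi(y)(f(z)-\tilde f(z))$ we have $F(H)=\mathcal R_n(f;A,iB)$.*

*Proof.* For fixed real $a$, the map $b\mapsto e^{i(aA+bB)}$ is entire, with norm at most $e^{|\operatorname{Im}b|\|B\|}$. By the Paley–Wiener theorem, there is an operator-valued distribution $\mathcal E_a$ in the variable $y$, supported in $[-\|B\|,\|B\|]$, such that $\mathcal E_a(e^{iby})=e^{i(aA+bB)}$ for all $b\in\mathbb C$. If $F(x,y)=\int\varphi_a(y)e^{iax}da$, then $F(H)=\int\mathcal E_a(\varphi_a)\,da$. This proves (1).

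In case (2),
$$\varphi_a(y)=\hat f(a)\chi(y)\Big(e^{-ay}-\sum_{k<n}\frac{(-ay)^k}{k!}\Big).$$
The claim follows from Taylor expansion in $t$ of the identity $\mathcal E_a(e^{-aty})=e^{ia(A+itB)}$. ∎

**Lemma 3.2.** *Let $B$ be compact and $F$ admissible. Then $F(A+iB)\in\mathcal L_1$. Suppose that $A_N$ are self-adjoint, that $e^{iaA_N}\to e^{iaA}$ strongly for every real $a$, and that $P_N$ are orthogonal projections tending strongly to $I$. Then $F(A_N+iP_NBP_N)\to F(A+iB)$ in $\mathcal L_1$.*

*Proof.* In case (a), write $B=B'+B''$ with self-adjoint summands, $B'$ of finite rank and $\|B''\|<\varepsilon$. Then $F(A+iB'')=0$ by Lemma 3.1. So we may replace the exponential in (2.1) by
$$e^{i(aA+bB)}-e^{i(aA+bB'')}=ib\int_0^1e^{is(aA+bB)}B'e^{i(1-s)(aA+bB'')}ds.$$
The trace norm of this operator is at most $|b|\|B'\|_1$.

In case (b), we have $\int b^k\hat F(a,b)\,db=0$ for $k<n$. So we may remove the first $n$ terms of the Dyson expansion in $b$. The remainder is
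$$(ib)^n\int_{s_l\ge0,\ \sum s_l=1}e^{is_0aA}Be^{is_1aA}\cdots B\,e^{is_n(aA+bB)}\,ds,$$
with trace norm at most $|b|^n\|B\|_n^n/n!$.

The same formulas apply to $A_N+iP_NBP_N$. The unitary factors and their adjoints converge strongly, by the Dyson series. The compressions of $B'$, respectively $B$, converge in $\mathcal L_1$, respectively $\mathcal L_n$. Dominated convergence completes the proof. ∎

## 4. The SSF in the complex plane

### 4.1. Finite dimension

For a matrix $H$, Definition 2.1 makes sense at every $w$ outside the spectrum.

**Proposition 4.1.** *Let $H=A+iB$ be a matrix, and let $\lambda_j$ be all its eigenvalues. Then $\kappa$ is integrable and vanishes outside the numerical range of $H$. Formula (2.2) holds for all $F\in\mathscr S(\mathbb R^2)$, and (2.3) holds as well.*

*Proof.* Put $w_\theta=\operatorname{Re}(e^{-i\theta}w)$ and $H_\theta=\operatorname{Re}(e^{-i\theta}H)$. With $M=H-w$, we have $U=M^{-1}M^*$ and
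$$2(H_\theta-w_\theta)=e^{-i\theta}M(I+e^{2i\theta}U).$$
The mean of $\log|1+e^{2i\theta}\mu|$ over $\theta$ is $\log^+|\mu|$, by Jensen's formula. Therefore
$$\frac1{2\pi}\int_0^{2\pi}\log|\det2(H_\theta-w_\theta)|\,d\theta=\log|\det(H-w)|+\kappa(w). \tag{4.1}$$
In particular, $\kappa$ is locally integrable.

Since $U^*MU=M$, the matrix $U$ preserves each Hermitian form $H_\theta-w_\theta$. If $w$ is outside the numerical range, one of these forms is definite. The eigenvalues of $U$ then have modulus one, and $\kappa(w)=0$.

Writing (2.1) in polar coordinates gives
$$F(H)=\frac1{2\pi}\int_0^{2\pi}g_\theta(H_\theta)\,d\theta,\qquad g_\theta(t)=\pi\int_{\mathbb R}|r|\,\hat F(r\cos\theta,r\sin\theta)\,e^{irt}\,dr.$$
The integral of $F$ over the line $w_\theta=t$ equals $2\pi\int\hat F(r\cos\theta,r\sin\theta)e^{irt}dr$. The map $\phi\mapsto\log|\cdot|*\phi''$ is the Fourier multiplier $\pi|r|$. Since also $\int\Delta F=0$, we obtain
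$$g_\theta(t)=\frac1{2\pi}\int_{\mathbb C}\log|2(t-w_\theta)|\,\Delta F(w)\,dx\,dy.$$
Sum this over the eigenvalues $t$ of $H_\theta$, average in $\theta$, and use (4.1):
$$\operatorname{Tr}F(H)=\frac1{2\pi}\int_{\mathbb C}\big(\log|\det(H-w)|+\kappa(w)\big)\Delta F(w)\,dx\,dy.$$
This is (2.2), because $\Delta\log|w-\lambda|=2\pi\delta_\lambda$.

Thus $F\mapsto\operatorname{Tr}F(H)$ is the compactly supported distribution
$$\nu=\sum_j\delta_{\lambda_j}+\frac1{2\pi}\Delta\kappa. \tag{4.2}$$
By (2.1), $\langle\nu,e^{i(ax+by)}\rangle=\operatorname{Tr}e^{i(aA+bB)}$. It follows that, for smooth $f$ and real $a,b$,
$$\langle\nu,f(ax+by)\rangle=\operatorname{Tr}f(aA+bB). \tag{4.3}$$
Take $(a,b)=(0,1)$. The compactly supported function $\frac1{2\pi}\int\kappa\,dx$ then has second derivative $\sum\delta_{b_j}-\sum\delta_{\operatorname{Im}\lambda_j}$, where $b_j$ are the eigenvalues of $B$. Integrating twice gives (2.3). ∎

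### 4.2. Infinite dimension

For $y\ne0$, let $\mathcal N(y)$ be the number of singular values of $B$ that are at least $|y|$, and put
$$\beta(y):=\operatorname{Tr}(|B|-|y|)_+.$$

**Lemma 4.2.** *The operator $U(x+iy)$ has at most $\mathcal N(y)$ eigenvalues outside the closed unit disk.*

*Proof.* Put $J=B-y$ and $R=(H-w)^{-1}$. Then $R-R^*=-2iR^*JR$, which gives $U^*JU=J$. Let $\mathcal K$ be a finite sum of root subspaces of $U$ for eigenvalues of modulus greater than one. For $v\in\mathcal K$,
$$\langle Jv,v\rangle=\langle JU^{-m}v,U^{-m}v\rangle\to0\qquad(m\to\infty).$$
So the form $J$ vanishes on $\mathcal K$. It is definite on the spectral subspace $\{|B|<|y|\}$, which has codimension $\mathcal N(y)$. Hence $\dim\mathcal K\le\mathcal N(y)$. ∎

*Proof of Theorem 2.2.* The first assertion follows from Lemma 4.2.

*Step 1: approximation.* Let $A_N=\lfloor NA\rfloor/N$. This operator has an orthonormal basis of eigenvectors. We can therefore choose finite rank orthogonal projections $P_N$ that commute with $A_N$ and tend strongly to $I$. Put
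$$H_N=A_N+iP_NBP_N.$$
Then $\|H_N-H\|\to0$. Each $H_N$ is the direct sum of a matrix and a self-adjoint operator. The self-adjoint summand contributes neither to $F(H_N)$, for admissible $F$, nor to the planar SSF $\kappa_N$ of $H_N$. So (2.2) and (2.3) hold for $H_N$, whose non-real eigenvalues we denote by $\lambda_j^N$.

Compression does not increase singular values. Hence, for almost every $y>0$,
$$\frac1{2\pi}\int\big(\kappa_N(x+iy)+\kappa_N(x-iy)\big)dx+\sum_j\big(|\operatorname{Im}\lambda_j^N|-y\big)_+\le\beta(y). \tag{4.4}$$

*Step 2: local convergence.* On compact subsets of $\mathbb C\setminus\mathbb R$, the eigenvalues of $H_N$ converge to those of $H$, with multiplicities. Let $w$ be non-real and outside the spectrum of $H$. Then $U_N(w)\to U(w)$ in norm, so the eigenvalues of modulus greater than $1+\varepsilon$ converge, for all but finitely many $\varepsilon>0$. The remaining eigenvalues contribute at most $\mathcal N(y)\varepsilon$. Thus $\kappa_N(w)\to\kappa(w)$.

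Lemma 4.2 also gives
$$\kappa_N(w)\le\mathcal N(y)\log\big(1+4\|B\|\,\|(H_N-w)^{-1}\|\big).$$
Consider a small disk around a non-real eigenvalue of $H$. The function $\prod(w-\lambda_j^N)\,(H_N-w)^{-1}$, with the product over the eigenvalues in that disk, is holomorphic there. It is bounded uniformly in large $N$, by the maximum principle. Consequently $\kappa_N$ is bounded in $L^2_{\rm loc}(\mathbb C\setminus\mathbb R)$, and $\kappa_N\to\kappa$ in $L^1_{\rm loc}(\mathbb C\setminus\mathbb R)$. By Fatou's lemma, (4.4) also holds for $H$.

*Step 3: passage to the limit.* By Lemma 3.2, $\operatorname{Tr}F(H_N)\to\operatorname{Tr}F(H)$. In case (a), the bound (4.4) and the decay of $F$ control the contribution of large $|x|$ uniformly in $N$. This proves (2.2).

In case (b), we have $|F|\le C|y|^n(1+|x|)^{-1}$ and $|\Delta F|\le C|y|^{n-2}(1+|x|)^{-1}$. We use the identity
$$t^n=n(n-1)\int_0^\infty y^{n-2}(t-y)_+\,dy,\qquad t\ge0. \tag{4.5}$$
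It shows that $y^{n-2}\beta(y)$ is integrable on $(0,\infty)$. Together with (4.4), it also shows that the strip $|y|<\varepsilon$ contributes at most $C\int_0^\varepsilon y^{n-2}\beta(y)\,dy$ to the right side of (2.2), uniformly in $N$. This tends to zero with $\varepsilon$, and (2.2) follows again.

*Step 4: the sum rule.* Apply (2.2) to $\chi(x/L)\psi(y)$, where $\psi\in D(\mathbb R\setminus\{0\})$, $\chi\in D(\mathbb R)$ and $\chi(0)=1$. The left side is the trace of $\chi(x)\psi(y)$ evaluated at $A/L+iB$. By Lemma 3.2, it tends to $\operatorname{Tr}\psi(B)$ as $L\to\infty$. Dominated convergence on the right gives
$$\operatorname{Tr}\psi(B)=\sum_j\psi(\operatorname{Im}\lambda_j)+\frac1{2\pi}\int\kappa\,\psi''(y)\,dx\,dy.$$
Since $\kappa=0$ for $|y|>\|B\|$, this yields (2.3). ∎

## 5. The SSF on the real line for Schatten class perturbations

### 5.1. Existence

We need to know that a moment of $\kappa$ has an integrable derivative. The proof applies Theorem 2.2 to the rescaled operators $A+i\varepsilon B$.

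**Lemma 5.1.** *If $B\in\mathcal L_n$ with $n\ge2$, then $m_{n-2}\in L^1$, $m_{n-1}\in W^{1,1}$, and*
$$\|m_{n-2}\|_{L^1}+\|m_{n-1}'\|_{L^1}\le C_n\|B\|_n^n.$$

*Proof.* The bound on $m_{n-2}$ and the integrability of $m_{n-1}$ follow from (2.3) and (4.5).

Write $y^{n-1}=\sum_h\psi_h(y)$ for $y\neq0$, where $h$ runs over $2^{\mathbb Z}$, the function $\psi_h$ is supported in $h\le|y|\le4h$, and $|\psi_h^{(l)}|\le Ch^{n-1-l}$ for $l\le2$. Put $u_h(x)=\int\psi_h(y)\kappa(x+iy)\,dy$. By (2.3),
$$\|u_h\|_{L^1}\le Ch^n\beta(h). \tag{5.1}$$

Let $g\in D(\mathbb R)$ and $F=g(x)\psi_h(y)$. Let $\kappa^\varepsilon$ and $\lambda_j^\varepsilon$ be the planar SSF and the non-real eigenvalues of $A+i\varepsilon B$. The function $F(x,y/\varepsilon)$, evaluated at this operator, gives $F(H)$. So (2.2) reads
$$\operatorname{Tr}F(H)=\sum_jg(\operatorname{Re}\lambda_j^\varepsilon)\,\psi_h\Big(\frac{\operatorname{Im}\lambda_j^\varepsilon}{\varepsilon}\Big)+\frac1{2\pi}\int\frac{\kappa^\varepsilon(x+i\varepsilon y)}{\varepsilon}\big(g\,\psi_h''+\varepsilon^2g''\psi_h\big)\,dx\,dy. \tag{5.2}$$
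By (2.3), at most $2\beta(h/2)/h$ eigenvalues contribute to the sum, and
$$\frac1{2\pi\varepsilon}\int\kappa^\varepsilon(x+i\varepsilon y)\,dx\le\beta(y).$$
Hence the sum in (5.2) and the term containing $g\psi_h''$ are both bounded by $C\|g\|_\infty h^{n-2}\beta(h/2)$, for every $\varepsilon>0$. The term containing $g''$ is $O(\varepsilon^2)$. Letting $\varepsilon\to0$, we find that $\operatorname{Tr}F(H)$ obeys the same bound.

Now take $\varepsilon=1$ in (5.2). We obtain
$$\Big|\int g''u_h\,dx\Big|\le C\|g\|_\infty h^{n-2}\beta(h/2).$$
So $u_h''$ is a finite measure of total variation at most $Ch^{n-2}\beta(h/2)$. Taylor's formula gives $\|u'\|_{L^1}\le h\|u''\|+2h^{-1}\|u\|_{L^1}$. With (5.1), this yields
$$\|u_h'\|_{L^1}\le Ch^{n-1}\beta(h/2).$$
The sum over $h$ is at most $C\int_0^\infty y^{n-2}\beta(y)\,dy\le C\|B\|_n^n$. ∎

*Proof of the direct part of Theorem 2.3.* The bound on the eigenvalues follows from (2.3) and (4.5). Assume first that $\hat f\in D(\mathbb R)$.

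Let $F$ be as in Lemma 3.1(2). It is admissible. For $|y|\le\|B\|$, we have
$$\Delta F=-\Delta\tilde f=-f^{(n)}(x)\frac{(iy)^{n-2}}{(n-2)!}-f^{(n+1)}(x)\frac{(iy)^{n-1}}{(n-1)!}.$$
Theorem 2.2, Lemma 5.1 and an integration by parts prove (2.4) and (2.5) for the pair $(A,A+iB)$.

For general $V$, put $X=\operatorname{Re}V$ and
$$P(t)=\mathcal R_n(f;H_0,X+tB)-\mathcal R_n(f;A,tB),\qquad t\in\mathbb C.$$
The terms $f(A+tB)$ cancel, so $P$ is a polynomial of degree less than $n$. Lagrange interpolation gives $P(i)=\sum_{l=0}^{n-1}c_lP(l)$, with coefficients depending only on $n$.

For real $t$, both perturbations in $P(t)$ are self-adjoint. We use [PSS, Theorem 1.1]: if $L$ and $W\in\mathcal L_n$ are self-adjoint, there is $\eta\in L^1$, with $\|\eta\|_{L^1}\le c_n\|W\|_n^n$, such that $\operatorname{Tr}\mathcal R_n(f;L,W)=\int f^{(n)}\eta$ for all Schwartz functions $f$. It follows that $\operatorname{Tr}P(i)$ has the same form, with an integrable function of norm at most $C_n\|V\|_n^n$. Since
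$$\mathcal R_n(f;H_0,V)=P(i)+\mathcal R_n(f;A,iB),$$
formula (2.4) follows.

For $f(z)=e^{iaz}$, both sides of (2.4) are continuous in $a$ and are $O(|a|^ne^{|a|\|V\|})$; on the left, this follows from the Dyson series. We have shown that they agree as distributions in $a$, so they agree for every $a$. Integration against $m$ gives the general case. The exponentials also determine $\hat\eta_n$, which gives uniqueness. ∎

### 5.2. The inverse problem

*Proof of the converse in Theorem 2.3.* Formula (2.4) is additive under direct sums with $\sum\|V\|_n^n<\infty$. The one-dimensional pair $H_0=\operatorname{Re}\lambda$, $V=i\operatorname{Im}\lambda$ has eigenvalue $\lambda$ and $\eta_n=0$. It therefore suffices to realize a given $\eta$ by a direct sum of matrix pairs in which $H$ has real spectrum. For such a pair, $\int\eta_n=\operatorname{Tr}V^n/n!$, as one sees by taking $f=e^{iaz}$ and letting $a\to0$.

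Let $|v|=1$. Let $V$ be diagonal, with one entry $v$ and $M$ entries $-i\operatorname{Im}v/M$. Then
$$\|V\|_n^n\le2,\qquad|\operatorname{Tr}V^n-v^n|\le M^{1-n},\qquad\operatorname{Tr}\operatorname{Im}V=0.$$
Choose an orthonormal basis in which $\operatorname{Im}V$ has zero diagonal. Let $H$ be the strictly upper triangular matrix with $\operatorname{Im}H=\operatorname{Im}V$. Then $H_0=H-V$ is self-adjoint. Denote the SSF of this pair by $\eta^0$.

The pair with background $x_0+\varepsilon H_0$ and perturbation $\varepsilon V$ has SSF $\varepsilon^{n-1}\eta^0((x-x_0)/\varepsilon)$. Take the direct sum of these pairs as $x_0$ runs over a grid of step $\varepsilon^n/\tau$ in a bounded interval $I$, where $\tau>0$. Since $n\ge2$, the step is $o(\varepsilon)$. By continuity of translations in $L^1$, the resulting SSF tends to $\tau(\int\eta^0)\mathbf 1_I$ in $L^1$ as $\varepsilon\to0$. The sum of the quantities $\|\varepsilon V\|_n^n$ is at most $2\tau|I|+o(1)$.

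As $v$, $\tau$ and $M$ are arbitrary, we can approximate any step function in this way. So every $\eta\in L^1$ lies within $\frac12\|\eta\|_{L^1}$ of the SSF of a matrix pair with real spectrum and $\|V\|_n^n\le C_n\|\eta\|_{L^1}$. Repeat the construction on the error, and take the direct sum of all the pairs obtained. ∎

**Remark 5.2.** Suppose that $V\in\mathcal L_1$ and that the two hypotheses of [BFN] hold on an interval $I$. Take $n=2$ and $f=(\cdot-w)^{-1}$ in (2.4), continue analytically in $w$, and compute the jump across $I$. By [BFN, Theorem 2.2], the distribution that defines their SSF is
$$f\mapsto\operatorname{Tr}\big(Vf'(H_0)\big)+\int f''\eta_2\,dx-\sum_j\big(f(\operatorname{Re}\lambda_j)+i\operatorname{Im}\lambda_j\,f'(\operatorname{Re}\lambda_j)\big),\qquad f\in D(I).$$
The last sum exhibits the contribution of the complex eigenvalues suggested by their examples.

## 6. The sharp constant in Matsaev's theorem

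### 6.1. Subharmonic majorization

For a function $F$ on the line or on the plane, put
$$\mathcal MF(z)=\int_0^1F(tz)\frac{1-t}{t}\,dt.$$
We use the following result.

**Theorem 6.1 (Heinävaara [He]).** *For Hermitian matrices $A$ and $B$, there is a positive measure $\mu$ on $\mathbb R^2\setminus\{0\}$ such that*
$$\int f(ax+by)\,d\mu=\operatorname{Tr}(\mathcal Mf)(aA+bB)$$
*for all real $a,b$ and all measurable $f$ for which $f(t)/t$ is locally integrable.*

Taking for $f$ the indicator of $\{|t|>R\}$ shows that $\mu$ has bounded support. Taking $f=|t|^p$ shows that $\int|z|\,d\mu<\infty$, and that
$$\|A\|_p^p=p(p+1)\int|x|^pd\mu,\qquad\|B\|_p^p=p(p+1)\int|y|^pd\mu. \tag{6.1}$$
The positivity of $\kappa$ gives the link between $\mu$ and the eigenvalues of $A+iB$.

**Proposition 6.2.** *Let $\lambda_j$ be all the eigenvalues of the matrix $A+iB$. If $G$ is subharmonic and locally Lipschitz on $\mathbb C$, with $G(0)=0$, then*
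$$\sum_j\mathcal MG(\lambda_j)\le\int G\,d\mu.$$

*Proof.* Let $\nu$ be the distribution (4.2). We claim that
$$\int F\,d\mu=\langle\nu,\mathcal MF\rangle$$
for all smooth $F$ with $F(0)=0$. For $F=e^{i(ax+by)}-1$, this follows from (4.3) and Theorem 6.1. These functions span a dense subspace of $\{F\in C^\infty:F(0)=0\}$, and both sides are continuous on that space. This proves the claim.

If $F$ is also subharmonic, then
$$\Delta\mathcal MF(z)=\int_0^1t(1-t)(\Delta F)(tz)\,dt\ge0.$$
Since $\kappa\ge0$, formula (4.2) gives $\int F\,d\mu\ge\sum_j\mathcal MF(\lambda_j)$.

Apply this to $F_\varepsilon=G*\rho_\varepsilon-(G*\rho_\varepsilon)(0)$, where $\rho_\varepsilon\geq0$ is a mollifier. On bounded sets, $F_\varepsilon\to G$ and $|F_\varepsilon(z)|\le C|z|$ uniformly in $\varepsilon$. Dominated convergence completes the proof. ∎

### 6.2. Proof of Theorem 2.4

Let first $1<p\le2$. Following Pichorides [Pi], put
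$$\alpha=\frac\pi{2p},\qquad b_p=\frac{\sin^{p-1}\alpha}{\cos\alpha},\qquad G(x+iy)=\operatorname{Re}\,(|y|+ix)^p.$$
The function $G$ is harmonic off the real axis. Across that axis, $\partial_yG$ has the nonnegative jump $2p|x|^{p-1}\cos\frac{(p-1)\pi}2$. So $G$ is subharmonic. It satisfies
$$|x|^p+b_p\,G(x+iy)\le\gamma_p^p\,|y|^p. \tag{6.2}$$

We recall the proof of (6.2). By homogeneity and symmetry, it amounts to $\phi(\theta)\le\tan^p\alpha$ on $[0,\frac\pi2)$, where
$$\phi(\theta)=\frac{\sin^p\theta+b_p\cos p\theta}{\cos^p\theta}.$$
The derivative $\phi'$ has the sign of $1-b_p\sin((p-1)\theta)/\sin^{p-1}\theta$. This expression vanishes at $\alpha$. It is nonincreasing, because the derivative of the quotient is $(p-1)\sin((2-p)\theta)/\sin^p\theta\geq0$. So the maximum of $\phi$ is $\phi(\alpha)=\tan^p\alpha$.

Integrate (6.2) against $\mu$. Since $\mathcal MG=G/(p(p+1))$, Proposition 6.2 and (6.1) give, for every matrix $A+iB$,
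$$\|A\|_p^p+b_p\sum_jG(\lambda_j)\le\gamma_p^p\,\|B\|_p^p. \tag{6.3}$$
If all the eigenvalues are purely imaginary, then $G(\lambda_j)=|\lambda_j|^p\ge0$. In that case $\|A\|_p\le\gamma_p\|B\|_p$.

*Proof of (2).* Let $B$ be a Hermitian matrix. Then $\mathcal TB$ is Hermitian, and $\mathcal TB+iB$ is block upper triangular, with diagonal blocks $iE_jBE_j$. Its spectrum is purely imaginary, so (6.3) gives $\|\mathcal TB\|_p\le\gamma_p\|B\|_p$.

For an arbitrary matrix $X$, apply this to $\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$ and the projections $E_j\oplus E_j$. The case $p>2$ follows by duality, since $\operatorname{Tr}((\mathcal TX)Y)=-\operatorname{Tr}(X\,\mathcal TY)$ and $\gamma_p=\gamma_{p'}$. For $X\in\mathcal L_p$, compress by finite rank projections that commute with the $E_j$ and pass to the limit.

*Proof of (1).* We use the triangular representation of Volterra operators [GK, Chapter I]. For every $\varepsilon>0$, there are orthogonal projections $E_1,\dots,E_N$ with sum $I$ such that $E_kQE_j=0$ for $k>j$ and $\|\sum_jE_jQE_j\|<\varepsilon$. Then
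$$\operatorname{Re}Q-\sum_jE_j(\operatorname{Re}Q)E_j=\mathcal T(\operatorname{Im}Q).$$
So $\operatorname{Re}Q$ is a norm limit of operators whose $\mathcal L_p$ norm is at most $\gamma_p\|\operatorname{Im}Q\|_p$. The claim follows from the lower semicontinuity of $\|\cdot\|_p$.

*Proof of (3).* Let $u$ be a matrix-valued trigonometric polynomial with conjugate function $\tilde u$. The block Toeplitz matrices $T_N(u)=(\hat u(k-j))_{1\le j,k\le N}$ satisfy $\mathcal TT_N(u)=-T_N(\tilde u)$. By Szegő's theorem,
$$N^{-1}\|T_N(u)\|_p^p\to\frac1{2\pi}\int_0^{2\pi}\|u(\theta)\|_p^p\,d\theta. \tag{6.4}$$
Now apply (2) and use the density of such polynomials.

*Proof of (4).* Put $H$ in upper triangular form, and let $\Lambda=\operatorname{diag}(\operatorname{Re}\lambda_j)$. Then $\operatorname{Re}H-\Lambda=\mathcal T(\operatorname{Im}V)$, so
$$H_0-\Lambda=\mathcal T(\operatorname{Im}V)-\operatorname{Re}V.$$
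The claim follows from (2) and Lidskii's inequality for the Hermitian matrices $H_0$ and $\Lambda$.

*Optimality.* This part is classical. Consider $f_s(z)=\big(\frac{1+z}{1-z}\big)^s-1$ on the unit disk. As $s\uparrow1/p$, we have $\|f_s\|_{H^p}\to\infty$ and $\|\operatorname{Im}f_s\|_{L^p}/\|\operatorname{Re}f_s\|_{L^p}\to\tan\frac\pi{2p}$. Approximate $f_s$ or $if_s$ in $H^p$ by polynomials $f$ with $f(0)=0$. The matrices $Q=T_N(f)$ are nilpotent. By (6.4), the ratio $\|\operatorname{Re}Q\|_p/\|\operatorname{Im}Q\|_p$ comes arbitrarily close to $\gamma_p$. This proves optimality in (1), (2) and (3). For (4), take $H=Q$ and $H_0=\operatorname{Re}Q$. ∎

## 7. Schrödinger operators with complex potentials

Let $H_0=-\Delta$ on $L^2(\mathbb R^d)$, and let $V$ be a bounded complex potential. As in [BFN], we pass to resolvents. Fix $c>\|V\|_\infty$, and put $X_0=(H_0+c)^{-1}$ and $X=(H+c)^{-1}$. The non-real eigenvalues of $X$ are the numbers $(\lambda_j+c)^{-1}$.

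**Corollary 7.1.** *If $V$ tends to zero at infinity, Theorem 2.2 applies to $X$. If $|V(x)|\le M(1+|x|)^{-\delta}$ for some $\delta>0$, Theorem 2.3 applies to the pair $(X_0,X)$ for every integer $n\ge2$ with $n>\max(d/\delta,d/4)$.*

*Proof.* Write $V=CWC$ with $C=|V|^{1/2}$ and $|W|\le1$. The resolvent identity gives
$$X-X_0=-X_0C\,(W-WCXCW)\,CX_0.$$
In the first case, $CX_0$ is compact. In the second, $CX_0\in\mathcal L_{2n}$ by the Kato–Seiler–Simon inequality [Si, Theorem 4.1]. ∎

Thus an integrable SSF of some order exists in every dimension and for every power rate of decay. The eigenvalues and spectral singularities of $H$ are not restricted in any way.

## 8. Explicit examples

### 8.1. A Jordan block

Let $H_0=0$ and $H=\begin{pmatrix}0&1\\0&0\end{pmatrix}$. The SSF of [BFN] is constant for this pair. Every $H_\theta$ has eigenvalues $\pm\frac12$, so (4.1) gives
$$\kappa(w)=2\log\frac{1+\sqrt{1-4|w|^2}}{2|w|}\quad\text{for }|w|<\tfrac12,$$
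and $\kappa=0$ elsewhere. Its integral is $\pi/2=\pi\operatorname{Tr}B^2$, in agreement with (4.2) applied to $F=y^2$. The planar SSF therefore detects the nilpotent part of $H$.

### 8.2. Exponential test functions

Let $A$ and $B\ge0$ be Hermitian matrices. Apply (4.2) and (4.3) to $\varepsilon A+iB$ and $F=e^{x/\varepsilon-ty}$. Since $\Delta F=\varepsilon^{-2}(1+\varepsilon^2t^2)F$, we obtain
$$\operatorname{Tr}e^{A-tB}=K_\varepsilon(t)+(1+\varepsilon^2t^2)L_\varepsilon(t).$$
Here $K_\varepsilon$ and $L_\varepsilon$ are Laplace transforms of positive measures on $[0,\|B\|]$, coming from the eigenvalues and from $\kappa$ respectively.

In particular, $0\le L_\varepsilon(t)\le\operatorname{Tr}e^{A-tB}$, so $K_\varepsilon+L_\varepsilon\to\operatorname{Tr}e^{A-tB}$ as $\varepsilon\to0$. The limit is again the Laplace transform of a positive measure. This is Stahl's theorem [St], formerly the Bessis–Moussa–Villani conjecture, which thus appears as a limiting case of Proposition 4.1.
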